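\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rd}[1]{\lfloor #1\rceil_p}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\LWE}{\mathsf{LWE}}
\newcommand{\LWR}{\mathsf{LWR}}
\newcommand{\LPN}{\mathsf{LPN}}
\newcommand{\INT}{\mathsf{INT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Term}{\mathsf{Term}}
\newcommand{\Sample}{\mathsf{Sample}}
\newcommand{\Lift}{\mathsf{Lift}}

\title{Learning with Rounding with Polynomial Modulus\\ and Unboundedly Many Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

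\begin{document}
\maketitle

\begin{abstract}
Learning with rounding (LWR) underlies compact key exchange protocols and simple lattice-based pseudorandom functions. Since its introduction in 2012, its hardness has been proved only when the modulus is super-polynomial or grows with the number of samples. We prove that ordinary LWR is hard for a fixed polynomial modulus and any polynomial number of samples. The proof uses learning with errors (LWE) with polynomial modulus, together with learning parity with noise (LPN) at noise rate $N^{-\delta}$ in dimension $N$, for an arbitrarily small constant $\delta>0$.
\begin{itemize}
\item Under LWE and LPN over prime fields, LWR in dimension $n$ is hard for every polynomially bounded prime $q$ and every rounding modulus $p\le q/n^{\varepsilon}$. The result extends to every polynomially bounded $q$ with a prime factor of at least $pn^{\varepsilon}$, which includes moduli divisible by $p$.
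\item Under LWE and a block variant of LPN, the same holds for all polynomially bounded moduli, including powers of two.
\item For prime moduli, and for all moduli under the block variant, we also obtain hardness of LWR with short secrets and of LWE with small uniform errors, again with no bound on the number of samples.
\end{itemize}
The reduction multiplies LWE samples to obtain errors of known sign, and uses LPN to hide the structure that the multiplication creates.
\end{abstract}

\section{Introduction}

Lattice problems are the main foundation for public-key cryptography that should withstand quantum computers. Much of the confidence in them comes from reductions: the learning with errors (LWE) problem is at least as hard as approximating worst-case lattice problems \cite{Reg09,PRS17}. Designers often prefer the learning with rounding (LWR) problem of Banerjee, Peikert and Rosen \cite{BPR12}. An LWR sample is a pair $(a,\rd{\ip{a}{s}})$, in which an inner product modulo $q$ is rounded to one of $p$ values. Rounding shortens messages and needs no randomness.

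Jin and Zhao \cite{JZ16} built key exchange from LWR and a reconciliation tool that they call key consensus (KC). Their protocol is proved secure under LWR. To relate LWR to LWE they point to a reduction of Bogdanov et al.\ \cite{BGMRR16}, which needs $q\ge 2m\beta p$, where $m$ is the number of samples and $\beta$ bounds the LWE error. The other known reductions have the same limitation. Either $q/p$ is super-polynomial \cite{BPR12}, or it grows essentially linearly with $m$ \cite{AKPW13,BLLSS15,AA16}. When a key is reused, as in a pseudorandom function, the adversary chooses $m$, and no polynomial modulus is covered.

The difficulty lies at the ends of the rounding intervals. If $q$ is polynomial, a noticeable fraction of the inner products fall exactly on an end, where a small error changes the rounded value. Newton and Richelson \cite{NR23} proved that a natural class of reductions, which process LWE samples one at a time, cannot get around this. Whether LWR with polynomial modulus and unboundedly many samples follows from standard assumptions has remained open.

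\subsection{Our Contributions}

We answer this question by using LWE together with learning parity with noise (LPN). The assumptions are stated in Section~\ref{sec:problems}. All concern only polynomial-size adversaries and polynomial moduli.

\begin{theorem}\label{th:main}
Fix $\varepsilon>0$. Let $q=q(n)$ be polynomially bounded and $2\le p\le q/n^{\varepsilon}$. Then $\LWR_{n,q,p}$ is hard, for any polynomial number of samples, in each of the following cases.
\begin{enumerate}
\item[(i)] The modulus $q$ is prime, or has a prime factor of at least $pn^{\varepsilon}$, and LWE and LPN over prime fields are hard (Assumptions~\ref{as:lwe} and~\ref{as:lpn}).
\item[(ii)] The modulus $q$ is arbitrary, and LWE and block LPN are hard (Assumptions~\ref{as:lwe} and~\ref{as:block}).
\end{enumerate}
For prime $q$ in (i), and for all $q$ in (ii), two further problems are hard: LWR with a secret uniform in $[-\gamma,\gamma]^n$, for any integer $n^{\varepsilon}\le\gamma<q/2$; and LWE with errors uniform in any given interval of at least $n^{\varepsilon}$ elements.
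\end{theorem}

Some lower bound on $q/p$ is needed, since for prime $q$ and constant $q/p$ the algorithm of Arora and Ge \cite{AG11} runs in polynomial time. Under sub-exponential LWE our bound $n^{\varepsilon}$ drops to a power of $\log n$. We do not obtain LWR from LWE alone. For some of the moduli in (i), a form of LPN is in fact implied by LWR (Section~\ref{sec:further}).

The reduction must produce vectors $a$ for which $\ip{a}{z}$ is uniform in a given interval, for a secret $z$ that it does not know. It has three ingredients.
\begin{itemize}
\item \emph{Errors of known sign.} An LWE sample is an affine polynomial whose value at the secret $s$ is small. From two samples we form a quadratic polynomial whose value at $s$ is small, never negative, and zero with noticeable probability. Such an error can always be pointed towards the middle of the interval, so the ends are reached and never crossed. The value of a polynomial at $s$ is a linear function of its coefficients, which supplies the new secret.
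\item \emph{Hiding the structure.} These polynomials are products, and are far from uniform. However, the products that vanish at $s$ span all quadratic polynomials that vanish at $s$. If each product is included with small probability, they act as sparse noise on that space. LPN lets us replace this noise by a uniform element of the space, which leaves the value at $s$ unchanged.
\item \emph{The order of the hybrids.} The LPN step is carried out by a reduction that knows $s$. The LWE step then removes $s$, and a second LPN step removes the remaining structure.
\end{itemize}

\subsection{Related and Concurrent Works}

The closest results change the rounding function. Montgomery \cite{Mon18} proved hardness, with polynomial modulus and unboundedly many samples, for a nonstandard lattice rounding problem. Qian \cite{Qia26} recently did so from LWE for a rounding map on vectors, with uniform public matrices, and states that ordinary scalar LWR is not covered. Qian shapes errors by calibrated random affine maps, and our Proposition~\ref{pr:calib} is an elementary step of that kind. Ding, Jain and Komargodski \cite{DJK26} obtain pseudorandom functions in $\mathsf{NC}^1$ from polynomial-modulus LWE by other constructions. Reductions to LWE with small uniform errors were known for a bounded number of samples \cite{DM13,MP13}. The lower bound of \cite{NR23} does not apply to our reduction, which combines many samples and uses a second assumption.

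We borrow several tools. Multiplying LWE samples as polynomials in the secret comes from homomorphic encryption \cite{BV11}. The passage from intervals to LWR is close to the reduction from uniform errors in \cite{BGMRR16}, and the passage to short secrets adapts \cite{ACPS09}. Reductions from LPN to dependent noise were studied in \cite{GMR24}, for nearly uniform noise on small batches.

\section{Preliminaries}

We write $x\gets S$ for a uniform draw from a finite set $S$, and $[i,j]$ for a range of integers. An \emph{interval} of $\Z_q$ is the image of at most $q$ consecutive integers. For $x\in\Z_q$ put $\rd{x}=\lfloor px/q+1/2\rfloor\bmod p$. The \emph{cell} $I_j=\{x:\rd{x}=j\}$ is an interval of $\lfloor q/p\rfloor$ or $\lceil q/p\rceil$ elements.

The letter $\pi$ always denotes a prime. A vector over $\Z_q$ is \emph{primitive} if it is nonzero modulo every $\pi\mid q$. The group $\GL_n(\Z_q)$ acts transitively on primitive vectors. Its density among all matrices is $\prod_{\pi\mid q}\prod_{i\le n}(1-\pi^{-i})\ge q^{-2}$, as each inner product exceeds $1/4$. We often use that a surjective homomorphism of finite groups maps the uniform distribution to the uniform distribution.

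\begin{fact}\label{fa:rot}
Let $z_0$ be primitive. Suppose that each answer $a$ of an oracle is, given the value $\ip{a}{z_0}$, uniform among the vectors with that value. Multiplying all answers by one matrix $R\gets\GL_n(\Z_q)$ gives the same oracle for the uniformly random primitive vector $z=R^{-T}z_0$.
\end{fact}

This holds because $\ip{Ra}{R^{-T}z_0}=\ip{a}{z_0}$. We allow algorithms to sample exactly from explicit rational distributions and from $\GL_n(\Z_q)$. An implementation with coin flips changes all probabilities by exponentially small amounts.

\subsection{The LWE, LWR and LPN Problems}\label{sec:problems}

A \emph{problem} $P$ is a pair of oracles, called real and ideal. The real oracle draws its secret once. The advantage $\Adv^P(\mathcal A)$ is the absolute difference between the acceptance probabilities of $\mathcal A$ with the two oracles. The problem is \emph{hard} if every polynomial-size circuit family has negligible advantage. In particular, no bound on the number of queries is fixed in advance. In the next three problems $a$ is a fresh uniform vector.
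\begin{itemize}
\item $\LWE_{k,q,\chi}$. The real oracle draws $s\gets\Z_q^k$ and returns $(a,\ip{a}{s}+e)$ with $e$ drawn from $\chi$. The ideal oracle returns uniform pairs.
\item $\LWR_{n,q,p}$. The real oracle draws $s\gets\Z_q^n$ and returns $(a,\rd{\ip{a}{s}})$. The ideal oracle returns $(a,\rd{u})$ with $u\gets\Z_q$.
\item $\LPN^h_{N,q,\eta}$. The real oracle draws $S\gets\Z_q^{h\times N}$ and returns $(a,Sa+f)$. The error $f\in\Z_q^h$ is zero with probability $1-\eta$, and is otherwise a uniform primitive vector. The ideal oracle returns uniform pairs.
\end{itemize}

Let $\chi_k$ be the rounded Gaussian of standard deviation $\sqrt k$, restricted to $[-k,k]$, with its probabilities approximated by rationals to within $2^{-k}$.

\begin{assumption}[LWE]\label{as:lwe}
$\LWE_{k,q,\chi_k}$ is hard for every polynomially bounded $q=q(k)$.
\end{assumption}

This follows from the worst-case hardness, for quantum circuits, of approximating GapSVP within polynomial factors \cite{Reg09,PRS17}. For given $q$ and $\varepsilon$ we use it for one fixed polynomial, independent of the adversary.

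\begin{assumption}[LPN over prime fields]\label{as:lpn}
There is $\delta>0$ such that $\LPN^1_{N,q,\eta}$ is hard for $\eta=1/\lceil N^{\delta}\rceil$ and every polynomially bounded sequence of primes $q=q(N)$.
\end{assumption}

This is the usual LPN problem, with a uniform nonzero error at rate $\eta$. It has been used over general fields in secure computation \cite{IPS09,BCGI18}, and with this noise rate in obfuscation \cite{JLS21}.

\begin{assumption}[Block LPN]\label{as:block}
There is $\delta>0$ such that $\LPN^h_{N,q,\eta}$ is hard for $\eta=1/\lceil N^{\delta}\rceil$, $h=\lceil\log_2^2N\rceil$ and every polynomially bounded $q=q(N)$.
\end{assumption}

Assumption~\ref{as:block} is less standard, and is used only in Theorem~\ref{th:main}(ii). It is a ring version of learning a subspace with noise \cite{DKL09}. For prime powers $q$ it follows from LPN with unit errors over the Galois ring of degree $h$ over $\Z_q$: write the samples in a basis, pad them to dimension $N$, and add $S'a$ for a uniform $S'$. We avoid $h=1$ when $4\mid q$, because an error that is never $2$ modulo $4$ invites linearization.

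\section{Learning from Intervals}

All parts of Theorem~\ref{th:main} pass through one problem.

\begin{definition}
In $\INT_{n,q,B}$, a query is an interval $I\subseteq\Z_q$ with $|I|\ge B$. The real oracle draws a uniform primitive $z\in\Z_q^n$, and answers $I$ with a uniform element of $\{a\in\Z_q^n:\ip{a}{z}\in I\}$. The ideal oracle answers with a uniform element of $\Z_q^n$.
\end{definition}

\begin{theorem}\label{th:int}
Let $q\ge2$ and $k,h,N,\beta,\lambda\ge1$ be integers. Let $\chi$ be a distribution on $[-\beta,\beta]$ that has a mode at $0$. Put
\[
r=\binom{k+2}{2},\qquad t=\lceil 5(hr\ln q+\lambda)\rceil,
\]
and suppose that
\begin{equation}\label{eq:params}
n\ge hrN+r,\qquad \eta\le\frac{1}{8t(2\beta+1)},\qquad B\ge10\lambda\beta^3 .
\end{equation}
For every $\mathcal A$ that makes at most $m$ queries there are $\mathcal B_0,\mathcal B_1,\mathcal B_2$ such that
\[
\Adv^{\INT_{n,q,B}}(\mathcal A)\le
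\Adv^{\LWE_{k,q,\chi}}(\mathcal B_0)+\sum_{i=1}^2\Adv^{\LPN^h_{N,q,\eta}}(\mathcal B_i)+5m2^{-\lambda}.
\]
Each $\mathcal B_i$ runs $\mathcal A$ once and makes at most $2tm$ queries. Its additional work is polynomial in $m,n,q,\lambda,\beta$ and the description lengths of $\chi$ and $\eta$.
\end{theorem}

\noindent\textsf{Remark:} The conditions \eqref{eq:params} do not involve $m$. Doubling the number of samples is paid for by increasing $\lambda$ by one, whereas earlier reductions must double $q/p$.

\medskip
Theorem~\ref{th:int} is proved in Sections~\ref{sec:sampler} and~\ref{sec:proof}. We first show what it gives.

\begin{lemma}\label{le:cons}
Let $q$ be polynomially bounded in $n$, let $2\le B\le\lfloor q/p\rfloor$, and suppose that $\INT_{n,q,B}$ is hard. Then so are:
\begin{enumerate}
\item[(a)] $\LWR_{n,q,p}$;
\item[(b)] $\LWR_{n,q,p}$ with a secret uniform in $[-\gamma,\gamma]^n$, if $B\le2\gamma+1\le q$;
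\item[(c)] LWE in dimension $n$ with errors uniform in an interval $J$, if $|J|\ge B$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vector with entries uniform in an interval of at least two elements fails to be primitive with probability at most $(2/3)^n\log_2q$. We may therefore condition all secrets on being primitive. Then $\ip{a}{z}$ is uniform when $a$ is uniform.

(a) Draw $u\gets\Z_q$, put $j=\rd{u}$, query $I_j$ to get $a$, and output $(a,j)$. This is a real or an ideal LWR sample, according to the oracle.

(b) Put $J=[-\gamma,\gamma]$. Query $J$ a total of $n$ times, let $C$ have the answers as rows, and repeat until $C$ is invertible. With the real oracle, each attempt has $Cz$ uniform in $J^n$. Given $Cz=y$, the matrix $C$ is uniform among the $q^{n(n-1)}$ solutions of this equation. None of these is invertible if $y$ is not primitive. If $y$ is primitive, then by transitivity the number of invertible solutions does not depend on $y$, and is at least $|\GL_n(\Z_q)|/q^n$.

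So with either oracle an attempt succeeds with probability $\Omega(q^{-2})$, and $nq^2$ attempts suffice except with negligible probability. With the real oracle, $z'=Cz$ is then uniform among the primitive vectors of $J^n$. Replace each later answer $a$ by $C^{-T}a$. Since $\ip{C^{-T}a}{z'}=\ip{a}{z}$, this simulates the real oracle with secret $z'$. It also preserves the ideal oracle. Continue as in (a).

(c) Draw $b\gets\Z_q$, query $b-J$ to get $a$, and output $(a,b)$. With the real oracle this pair is uniform subject to $b-\ip{a}{z}\in J$. With the ideal oracle it is uniform.
\end{proof}

\section{Construction and Analysis of the Sampler}\label{sec:sampler}

Throughout this section and the next, the parameters are those of Theorem~\ref{th:int}. Let $V$ and $W$ be the modules of formal polynomials over $\Z_q$ in $X=(X_1,\dots,X_k)$ of degree at most $1$ and at most $2$. Thus $W\cong\Z_q^r$, and products of two elements of $V$ span $W$.

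For $s\in\Z_q^k$, let $V_s\subset V$ and $W_s\subset W$ consist of the polynomials that vanish at $s$. The $X_i-s_i$ form a basis of $V_s$. Together with their products of degree two they form a basis of $W_s$. Hence $W=\Z_q\oplus W_s$, and the products $\ell g$ with $\ell\in V_s$ and $g\in V$ span $W_s$.

Put $\chi_0=\chi(0)\ge1/(2\beta+1)$, and define
\[
\theta=\frac{\eta}{\chi_0+\eta(1-\chi_0)},\qquad \rho=\theta(1-\chi_0).
\]
Direct calculation and \eqref{eq:params} give
\begin{equation}\label{eq:theta}
\theta\chi_0=(1-\rho)\eta,\qquad t\rho\le t\theta\le t\eta/\chi_0\le1/8 .
\end{equation}

Algorithm~\ref{al:sample} has access to an LWE oracle. Its aim is to output a polynomial whose value at the LWE secret is uniform in $I$. The distribution $\nu_L$ on $[0,L-1]$ is defined after Proposition~\ref{pr:calib}. The sign $u_L(x)$ is $1$ for $x<L/2$ and $-1$ otherwise.

\begin{algorithm}[H]
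\caption{Sampling a quadratic polynomial with value in an interval}\label{al:sample}
\begin{algorithmic}[1]
\Procedure{Term}{}
\State get $(a,b)$ and $(a',b')$ from the LWE oracle, and draw $\xi\gets\{0,1\}$
\State $\ell=b-\ip{a}{X}$, \quad $\ell'=b'-\ip{a'}{X}$, \quad $g=(\beta+2)\ell+\ell'+\xi$
\State \textbf{return} $\ell g\in W$
\EndProcedure
\Procedure{Sample}{$I$} \Comment{$I=y_0+[0,L-1]$ with $L\ge B$}
\State draw $x$ from $\nu_L$, and put $u=u_L(x)$
\For{$i=1,\dots,t$}
\State with probability $\theta$ put $\tau_i=\Term()$; otherwise put $\tau_i=0$
\EndFor
\State \textbf{return} $y_0+x+u\sum_i\tau_i\in W$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Errors of Known Sign}

\begin{proposition}\label{pr:term}
Suppose $\Term$ uses the real oracle with secret $s$, and its two samples have errors $e,e'$.
\begin{enumerate}
\item[(a)] The value $(\ell g)(s)$ is the residue of the integer $v=e\bigl((\beta+2)e+e'+\xi\bigr)$. We have $0\le v\le5\beta^3$, and $v=0$ exactly when $e=0$.
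\item[(b)] Given $e=0$, the factors $\ell$ and $g$ are independent and $\ell$ is uniform in $V_s$. Moreover $g=e'+\xi+g_0$, where $g_0$ is uniform in $V_s$ and independent of $(e',\xi)$.
\end{enumerate}
If $\Term$ uses the ideal oracle, then $\ell$ and $g$ are independent and uniform in $V$.
\end{proposition}

\begin{proof}
With the real oracle, $\ell=e-\ip{a}{X-s}$ is $e$ plus an independent uniform element of $V_s$. Likewise $\ell'=e'+\ell_0'$ with $\ell_0'$ uniform in $V_s$.

If $e\ne0$, then $|(\beta+2)e|>|e'+\xi|$, so the two factors of $v$ are nonzero and have the same sign. Also $v\le\beta(\beta^2+3\beta+1)\le5\beta^3$. This proves (a).

If $e=0$, then $\ell\in V_s$, and $g_0=(\beta+2)\ell+\ell_0'$ is uniform in $V_s$ and independent of $(\ell,e',\xi)$. This proves (b). With the ideal oracle, $\ell$ and $\ell'$ are independent and uniform in $V$, and hence so are $\ell$ and $g$.
\end{proof}

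\subsection{Correctness Analysis}

An error that points inwards moves some mass away from the ends of the interval. The choice of $\nu_L$ compensates for this exactly.

\begin{proposition}\label{pr:calib}
Let $Y$ be a random variable in $[0,D]$ with $\Pr[Y=0]\ge7/8$, and let $L\ge2D$. There is a distribution $\nu$ on $[0,L-1]$ such that $x+u_L(x)Y$ is uniform in $[0,L-1]$ when $x$ is drawn from $\nu$ independently of $Y$. It can be computed from the law of $Y$ by solving a linear system of size $L$.
\end{proposition}

\begin{proof}
Since $L\ge2D$, the number $x+u_L(x)Y$ always lies in $[0,L-1]$. So $P(x,y)=\Pr[x+u_L(x)Y=y]$ is a stochastic matrix. Write $P=\alpha\,\mathrm{Id}+E$ with $\alpha=\Pr[Y=0]$ and $E\ge0$. A step of length $j\ge1$ can reach $y$ only from $y-j$ or $y+j$. Hence each column of $E$ has sum at most $2(1-\alpha)\le1/4$.

On row vectors, the map $w\mapsto(\mathbf 1-wE)/\alpha$ therefore sends the real cube $\{0\le w\le2\}$ into itself. It contracts the maximum norm by a factor of $2/7$. Its fixed point $w$ is nonnegative and is the unique solution of $wP=\mathbf 1$. As $P$ is stochastic, the entries of $w$ sum to $L$. Take $\nu=w/L$.
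\end{proof}

Let $v_i$ be the integer attached to $\tau_i$ by Proposition~\ref{pr:term}(a), with $v_i=0$ if $\Term$ is not called, and let $Z=\sum_iv_i$. The law of $Z$ does not depend on $s$, and can be computed by convolution. Put $D=5\lambda\beta^3$. Let $Y=Z$ if $Z\le D$, and $Y=0$ otherwise. By \eqref{eq:theta}, $\Pr[Y\ne0]\le t\theta\le1/8$. For $L\ge B\ge2D$, we define $\nu_L$ to be the distribution given by Proposition~\ref{pr:calib} for this $Y$.

\begin{theorem}\label{th:value}
For every $s$ and every interval $I$ with $|I|\ge B$, let $c=\Sample(I)$ be computed with the real oracle with secret $s$. Then $c(s)$ is within statistical distance $2^{-\lambda}$ of uniform in $I$.
\end{theorem}

\begin{proof}
We have $c(s)=y_0+x+u_L(x)Z$. If $Z$ is replaced by $Y$, this is exactly uniform in $I$. The two differ only if $\Term$ is called at least $\lambda$ times, which has probability at most $\binom t\lambda\theta^\lambda\le(t\theta)^\lambda\le2^{-\lambda}$.
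\end{proof}

\section{Security Proof}\label{sec:proof}

\subsection{Hiding the Structure with LPN}

For a submodule $H\subseteq W$, a tuple $M\in H^h$ and a vector $f\in\Z_q^h$, write $M\cdot f=\sum_jf[j]M[j]\in H$. We first express the output of $\Sample$ in terms of LPN errors.

\begin{lemma}\label{le:decomp}
Let $H=W_s$ if $\Sample$ uses the real oracle with secret $s$, and $H=W$ if it uses the ideal oracle. Given $I$, and given $s$ in the first case, one can efficiently draw $(c_0,M_1,\dots,M_t)\in W\times(H^h)^t$ with these properties.
\begin{enumerate}
\item[(a)] If $f_1,\dots,f_t$ are fresh independent $\LPN^h_{N,q,\eta}$ errors, then $c_0+\sum_iM_i\cdot f_i$ is distributed as $\Sample(I)$.
\item[(b)] The tuples $M_1,\dots,M_t$ span $H^h$, except with probability at most $2^{-\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the real case, let $F=V_s$ and let $\Gamma$ be the law of $g$ in Proposition~\ref{pr:term}(b). In the ideal case, let $F=V$ and let $\Gamma$ be uniform on $V$. Draw $x$ and $u$ as in $\Sample$. Then treat each index $i$ independently as follows.
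\begin{itemize}
\item With probability $\rho$, put $M_i=0$ and draw $\tau_i$ from the law of $\Term$. In the real case, condition this law on $e\ne0$.
\item Otherwise put $\tau_i=0$. Draw $\ell_1,\dots,\ell_h\gets F$, draw $g$ from $\Gamma$, and put $M_i=u\,(\ell_1g,\dots,\ell_hg)$.
\end{itemize}
Finally put $c_0=y_0+x+u\sum_i\tau_i$.

(a) For each primitive $f$, the sum $\sum_jf[j]\ell_j$ is uniform in $F$. So the second branch contributes $u\ell g$ with probability $(1-\rho)\eta=\theta\chi_0$, where $\ell\gets F$ and $g$ is drawn independently from $\Gamma$. By Proposition~\ref{pr:term}, $\ell g$ has the law of $\Term$ given $e=0$ in the real case, and the law of $\Term$ in the ideal case. The first branch has probability $\theta(1-\chi_0)$. In both cases, index $i$ thus contributes $u\cdot\Term()$ with probability $\theta$ and zero otherwise, as required.

(b) Fix $x$, a prime $\pi\mid q$, and a nonzero homomorphism $\varphi:H^h\to\Z_\pi$. Write $\varphi(M)=\sum_j\varphi_j(M[j])$ and choose $j$ with $\varphi_j\ne0$. Products from $F\times V$ span $H$. So there is $\ell^*\in F$ for which $\psi(g)=\varphi_j(\ell^*g)$ is a nonzero homomorphism on $V$.

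We claim that $\psi(g)\ne0$ with probability at least $1/2$ under $\Gamma$. This is clear in the ideal case. In the real case it is clear if $\psi$ is nonzero on $V_s$, because $g_0$ is uniform. If $\psi$ vanishes on $V_s$, then $\psi(1)\ne0$ and $\psi(g)=(e'+\xi)\psi(1)$, which is nonzero for at least one of the two values of $\xi$.

When $\psi(g)\ne0$, the homomorphism $\ell\mapsto\varphi_j(\ell g)$ is nonzero on $F$. Then $\varphi(M_i)\ne0$ with probability at least $1/2$ over $\ell_j$. Altogether $\Pr[\varphi(M_i)\ne0]\ge(1-\rho)/4\ge1/5$, independently for each $i$.

If the $M_i$ do not span $H^h$, they all lie in the kernel of some such $\varphi$. The number of choices for $(\pi,\varphi)$ is at most $\sum_{\pi\mid q}\pi^{hr}\le q^{hr}$. So this happens with probability at most $q^{hr}e^{-t/5}\le2^{-\lambda}$.
\end{proof}

The tuples $M_i$ change from one query to the next, while the secret must stay fixed. The next lemma achieves this by absorbing them into the public vector.

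\begin{lemma}\label{le:mix}
Let $H$ and $(c_0,M_1,\dots,M_t)$ be as in Lemma~\ref{le:decomp}. Consider two oracles. Each draws a uniform linear map $T:\Z_q^{n-r}\to W$ once, and answers a query $I$ by $(A,TA+c)$ with a fresh $A\gets\Z_q^{n-r}$. The first uses $c=c_0+\sum_iM_i\cdot f_i$, and the second uses $c=c_0+w$ with $w\gets H$.

There is an efficient simulator, given $s$ when $H=W_s$, that uses $t$ samples of $\LPN^h_{N,q,\eta}$ per query. Over $m$ adaptive queries, it is within statistical distance $m2^{-\lambda}$ of the first oracle if the LPN oracle is real, and of the second oracle if the LPN oracle is ideal.
\end{lemma}

\begin{proof}
The simulator fixes a basis $E_1,\dots,E_d$ of $H^h$, where $d\le hr$, and draws a uniform linear map $T':\Z_q^{n-r}\to W$. On a query $I$, it draws $(c_0,M_1,\dots,M_t)$ and writes $M_i=\sum_j\mu_{ij}E_j$. It takes LPN samples $(a_i,b_i)$ for $i\le t$ and puts
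\[
A_j=\sum_i\mu_{ij}a_i\in\Z_q^N\qquad(j\le d).
\]
It forms $A$ from $(A_1,\dots,A_d)$ by appending $n-r-dN\ge0$ uniform entries. Its answer is
\[
\Bigl(A,\ T'A+c_0+\sum_iM_i\cdot b_i\Bigr).
\]

Condition on $(c_0,M_1,\dots,M_t)$, and suppose that the $M_i$ span $H^h$. Then the rows of $(\mu_{ij})$ span $\Z_q^d$. So the map $(a_i)_i\mapsto(A_j)_j$ is onto, and $A$ is uniform.

Suppose the LPN oracle is real, so that $b_i=Sa_i+f_i$. Then $A$ is independent of the $f_i$, and
\[
\sum_iM_i\cdot b_i=\sum_jE_j\cdot(SA_j)+\sum_iM_i\cdot f_i .
\]
The first sum on the right is $T_SA$, for a linear map $T_S$ that depends only on $S$ and the fixed basis. The answer is therefore that of the first oracle with $T=T'+T_S$. This map is uniform and is the same for all queries.

Suppose the LPN oracle is ideal. The entries of the $M_i$ span $H$, and the $b_i$ are uniform and independent of $A$. So $\sum_iM_i\cdot b_i$ is uniform in $H$ and independent of $A$. The answer is that of the second oracle with $T=T'$.

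In both cases, once $T'$ and any LPN secret are fixed, each answer can be coupled with that of the target oracle unless the $M_i$ fail to span. Lemma~\ref{le:decomp}(b) and a union bound over the queries finish the proof.
\end{proof}

\subsection{The Sequence of Games}

\begin{proof}[Proof of Theorem~\ref{th:int}]
Identify $\Z_q^n$ with $\Z_q^{n-r}\times W$. In Game $G_0$, the adversary $\mathcal A$ interacts with the real $\INT$ oracle. Each of the games $G_1,\dots,G_5$ first draws $s\gets\Z_q^k$, $R\gets\GL_n(\Z_q)$ and a uniform linear map $T:\Z_q^{n-r}\to W$. It answers a query $I$ by
\[
R\,(A,\ TA+c),\qquad A\gets\Z_q^{n-r}.
\]
The games differ only in how $c\in W$ is drawn.
\begin{center}
\begin{tabular}{cl}
\hline
$G_1$ & $c=y+w$, with $y\gets I$ and $w\gets W_s$\\
$G_2$ & $c=\Sample(I)+w$, with the real LWE oracle for $s$ and $w\gets W_s$\\
$G_3$ & $c=\Sample(I)$, with the real LWE oracle for $s$\\
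$G_4$ & $c=\Sample(I)$, with the ideal LWE oracle\\
$G_5$ & $c\gets W$\\
\hline
\end{tabular}
\end{center}
Let $P_i$ be the probability that $\mathcal A$ accepts in $G_i$.

\emph{From $G_0$ to $G_1$.} The functional $(A,C)\mapsto(C-TA)(s)$ on $\Z_q^{n-r}\times W$ is onto $\Z_q$. So it equals $\ip{\cdot}{z_0}$ for a primitive $z_0$. The map $(A,c)\mapsto(A,TA+c)$ is a bijection, and $\ip{(A,TA+c)}{z_0}=c(s)$. In $G_1$, the polynomial $c$ is uniform subject to $c(s)\in I$. Hence $(A,TA+c)$ is uniform subject to its inner product with $z_0$ lying in $I$. Fact~\ref{fa:rot} gives $P_0=P_1$.

\emph{From $G_1$ to $G_2$.} Since $W=\Z_q\oplus W_s$, in both games $c$ is the constant $c(s)$ plus an independent uniform element of $W_s$. Theorem~\ref{th:value} gives $|P_1-P_2|\le m2^{-\lambda}$.

\emph{From $G_2$ to $G_3$.} The distinguisher $\mathcal B_1$ draws $s$ and $R$ itself. It runs the simulator of Lemma~\ref{le:mix} with $H=W_s$ and multiplies the answers by $R$. By Lemma~\ref{le:decomp}(a), the first oracle of Lemma~\ref{le:mix} yields $G_3$. The second yields $G_2$, because $\sum_iM_i\cdot f_i\in W_s$ is absorbed by $w$. So $|P_2-P_3|\le\Adv(\mathcal B_1)+2m2^{-\lambda}$.

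\emph{From $G_3$ to $G_4$.} These games use $s$ only inside the LWE oracle. The distinguisher $\mathcal B_0$ draws $R$ and $T$ and runs $\Sample$ with its own oracle. So $|P_3-P_4|=\Adv(\mathcal B_0)$.

\emph{From $G_4$ to $G_5$.} The distinguisher $\mathcal B_2$ draws $R$ and runs the simulator of Lemma~\ref{le:mix} with $H=W$. The two oracles yield $G_4$ and $G_5$. So $|P_4-P_5|\le\Adv(\mathcal B_2)+2m2^{-\lambda}$.

All answers in $G_5$ are uniform and independent, as with the ideal $\INT$ oracle. Adding the bounds proves the theorem.
\end{proof}

\section{Parameter Selection and Evaluation}

\subsection{Moduli with a Large Prime Factor}

Theorem~\ref{th:int} with $h=1$ handles prime moduli. The following lemma extends it to their multiples.

\begin{lemma}\label{le:lift}
Let $q=q_0q_1$ be polynomially bounded in $n$. If $\INT_{n-1,q_1,B}$ is hard and Assumption~\ref{as:lpn} holds, then $\INT_{n,q,q_0B}$ is hard.
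\end{lemma}

\begin{proof}
For $d\mid q$, define an oracle $\mathcal O_d$ with a uniform primitive secret $z$. On a query $I$, it draws $y\gets I$ and $w\gets d\Z_q$, and returns a uniform vector whose inner product with $z$ is $y+w$. Then $\mathcal O_q$ is the real oracle and $\mathcal O_1$ is the ideal one.

By Fact~\ref{fa:rot}, it suffices to simulate these oracles for any secret with last entry $1$, even an unknown one. For such a secret, an answer $(a,a_n)$ is correctly distributed if its inner product with the secret has the right law and $a$ is uniform and independent of it.

\emph{From $\mathcal O_q$ to $\mathcal O_{q_0}$.} We use an $\INT_{n-1,q_1,B}$ oracle. Draw $y\gets I$ and let $x\in[0,q_0-1]$ be its residue modulo $q_0$. The set $J=\{v\in\Z_{q_1}:x+q_0v\in I\}$ is an interval of at least $B$ elements. Draw $x'\gets\Z_{q_1}$, query $J-x'$, and lift the answer uniformly to $a\in\Z_q^{n-1}$. Return $(a,x+q_0x')$.

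If the oracle is real with secret $s$, take $z=(q_0s,1)$. The inner product is $x+q_0v$, where $v=x'+\ip{a}{s}\bmod q_1$ is uniform in $J$ and independent of $x'$ given $x$. It is thus uniform in $I$. Given $(x,v)$, the value $\ip{a}{s}=v-x'$ is uniform, and so $a$ is uniform. This simulates $\mathcal O_q$. If the oracle is ideal, we simulate $\mathcal O_{q_0}$ with $z=(0,1)$.

\emph{From $\mathcal O_{\pi d}$ to $\mathcal O_d$, where $\pi d\mid q_0$.} We use $\LPN^1_{n-1,\pi,\eta}$, where $\eta\le1/4$ for large $n$. Its error $f$ is uniform in $\Z_\pi$ with probability $\eta'=\eta\pi/(\pi-1)\le1/2$, and is zero otherwise.

For $y\gets I$, write $y\equiv x+dv\pmod{\pi d}$ with $x\in[0,d-1]$ and $v\in\Z_\pi$. Each class modulo $\pi d$ contains $j$ or $j+1$ elements of $I$, for some $j\ge1$. Hence $\Pr[v\mid x]\ge1/(2\pi)\ge\eta'/\pi$ for all $v$. Draw $x$ with its law, and then $v_0\in\Z_\pi$ with probabilities $(\Pr[v\mid x]-\eta'/\pi)/(1-\eta')$. Then $v_0-f$ has the law of $v$ given $x$.

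Take an LPN sample $(\bar a,b)$, lift $\bar a$ uniformly to $a\in\Z_q^{n-1}$, and draw $w\gets\pi d\Z_q$. Return $(a,\ x+d(v_0-b)+w)$. If the sample is real with secret $s$, take $z=(ds,1)$, representing $s$ by integers. The inner product is uniform in the class of $x+d(v_0-f)$ modulo $\pi d$, independently of $a$. This simulates $\mathcal O_{\pi d}$. If $b$ is uniform, we simulate $\mathcal O_d$ with $z=(0,1)$.

At most $\log_2q$ steps of the second kind lead from $\mathcal O_{q_0}$ to $\mathcal O_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let $\delta$ be the constant of the LPN assumption in use, and put
\[
\zeta=\min\{\varepsilon,\delta,1\}/10,\qquad k=\beta=\lambda=\lceil n^{\zeta}\rceil,\qquad N=\lfloor\sqrt n\rfloor,\qquad B=10k^4 .
\]
Take $\chi=\chi_k$ and $\eta=1/\lceil N^\delta\rceil$. Take $h=1$ for prime $q$ in case (i), and $h=\lceil\log_2^2N\rceil$ in case (ii). Then $t=n^{2\zeta+o(1)}$, and for large $n$,
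\[
hrN+r=n^{1/2+2\zeta+o(1)}\le n-1,\qquad 8t(2\beta+1)=n^{3\zeta+o(1)}\le N^\delta,\qquad B\le n^\varepsilon-1 .
\]
So \eqref{eq:params} holds, in dimension $n$ and also in dimension $n-1$.

The dimensions $k$ and $N$ are fixed powers of $n$, up to rounding. Hence $q$, $m$ and the sizes of the $\mathcal B_i$ are polynomial in each of them, and $m2^{-\lambda}$ is negligible. The assumptions concern circuits and arbitrary polynomially bounded sequences of moduli, so they make the three advantages in Theorem~\ref{th:int} negligible in $n$. Thus $\INT_{n,q,B}$ is hard. Lemma~\ref{le:cons} gives all the claims for prime $q$ and for case (ii).

Finally let $q=q_0q_1$, where $q_1\ge pn^\varepsilon$ is prime. The above shows that $\INT_{n-1,q_1,B}$ is hard. By Lemma~\ref{le:lift}, so is $\INT_{n,q,q_0B}$. Since $q_0B\le\lfloor q/p\rfloor$, Lemma~\ref{le:cons}(a) applies. \qed

\subsection{Smaller Ratios, and the Role of LPN}\label{sec:further}

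Suppose that, for some $0<\omega\le1$, circuits of size $2^{k^\omega}$ have advantage at most $2^{-k^\omega}$ against $\LWE_{k,q,\chi_k}$ for all $q\le2^{k^\omega}$. Take $k=\beta=\lambda=\lceil(\log_2n)^{2/\omega}\rceil$ in the proof above. Then $2^{k^\omega}$ and $2^\lambda$ are super-polynomial in $n$, and \eqref{eq:params} still holds. So Theorem~\ref{th:main} holds with $n^\varepsilon$ replaced by $10k^4=O((\log n)^{8/\omega})$.

For some moduli, a form of LPN is necessary. Let $p$ be even and let $q/p$ be an odd integer. For a primitive secret, an LWR sample $(a,j)$ satisfies $\ip{a}{s}=(q/p)j+e$, where $j$ is uniform and $e$ is independent and uniform in an interval of odd length $q/p$. Modulo $2$ we get $j\equiv\ip{a}{s}+e$. Each value of $e$ is compatible with $p/2$ values of $j$ for either parity of $\ip{a}{s}$, so $e$ is independent of $a\bmod2$. Up to a known flip of the label, this is a binary LPN sample with noise rate $1/2-p/(2q)$. Ideal samples map to uniform ones.

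A proof of Theorem~\ref{th:main}(i) from LWE alone would therefore also derive binary LPN with inverse-polynomial bias from LWE. This observation does not apply to prime $q$, and its noise rate is higher than that of Assumption~\ref{as:lpn}.

\section{LWR-Based Key Exchange with a Reusable Secret}

We apply Theorem~\ref{th:main} to a variant of the protocol of \cite{JZ16}, in which one responder serves any number of initiators with one secret.

We use the following result of \cite[Section~3.2]{JZ16}, for one-bit hints. If $(2d+1)\kappa<q/2$, there are efficient algorithms $\mathsf{Con}$ and $\mathsf{Rec}$ with these properties. On input $\sigma\in\Z_q$, $\mathsf{Con}$ outputs a key $K\in\Z_\kappa$ and a hint $v$. We have $\mathsf{Rec}(\sigma',v)=K$ whenever $\sigma'$ is within cyclic distance $d$ of $\sigma$. If $\sigma$ is uniform, then $K$ is uniform and independent of $v$.

Let $\Lift(j)$ be a uniform element of the cell $I_j$, applied to vectors entry by entry. The matrix $A\gets\Z_q^{n\times n}$ is public, and all secrets are uniform in $[-\gamma,\gamma]^n$.
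\begin{enumerate}
\item The responder draws a secret $x$ and publishes $y=\rd{A^Tx}$.
\item Initiator $i$ draws a secret $x_i$ and sends $y_i=\rd{Ax_i}$.
\item The responder computes $w_i=\Lift(y_i)$, $\sigma_i=\Lift(\rd{\ip{w_i}{x}})$ and $(K_i,v_i)=\mathsf{Con}(\sigma_i)$. It sends $v_i$.
\item Initiator $i$ outputs $\mathsf{Rec}(\ip{x_i}{\Lift(y)},v_i)$.
\end{enumerate}

\begin{theorem}
Let $q,p,\gamma$ and the assumptions be as in the short-secret part of Theorem~\ref{th:main}, with $p\ge15n\gamma\kappa$. Put $d=(2n\gamma+1)(\lceil q/p\rceil-1)$. Then the parties always agree. For any polynomial number of honest initiators, the keys $K_i$ are jointly indistinguishable from uniform given $A$ and all messages.
\end{theorem}

\begin{proof}
Two elements of a cell are within distance $\lceil q/p\rceil-1$. Both $\sigma_i$ and $\ip{x_i}{\Lift(y)}$ approximate $x_i^TA^Tx$, and their errors add up to at most $d$. Also $(2d+1)\kappa\le7n\gamma\kappa q/p<q/2$. This proves agreement.

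For security, replace each $y_i$ in turn by the rounding of a uniform vector. Each step uses short-secret LWR with $n$ samples. The $w_i$ are now uniform, and $y_i=\rd{w_i}$. So $(A^T,y)$ and the pairs $(w_i,\rd{\ip{w_i}{x}})$ are LWR samples with the single secret $x$, whose number grows with the number of initiators. By Theorem~\ref{th:main} we may replace them by ideal samples. Then the $\sigma_i$ are uniform and independent of each other and of $A$, $y$ and the $y_i$. Hence the $K_i$ are uniform and independent of the adversary's view.
\end{proof}

\section{More Applications and Future Works}

When $p\mid q$, Theorem~\ref{th:main} says that $a\mapsto\rd{\ip{a}{s}}$ is a weak pseudorandom function. For example, under LWE and LPN over prime fields, this holds for $p=2$ and $q=2q_1$, with any polynomially bounded prime $q_1\ge2n^\varepsilon$. Constructions that use LWR with an unrestricted number of samples can now be instantiated with such polynomial moduli. These include the synthesizer of \cite{BPR12} and the random-oracle key-homomorphic pseudorandom function of \cite{BLMR13}.

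Several questions remain. We do not know whether LPN can be removed for prime moduli, or whether binary LPN can replace block LPN for powers of two. Our reduction loses a polynomial factor in the dimension and needs $q/p$ to grow, so it does not justify concrete parameters such as $q/p=8$ in \cite{JZ16}. It also does not preserve ring structure, which leaves the corresponding question for Ring-LWR open.

\end{document}
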